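\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bdelta}{\boldsymbol{\delta}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
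\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Hsc}{H^{\rm sc}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\wL}{\widetilde{\Lambda}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The equivariant main conjecture at Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with a rational $p$-isogeny, and let $F/\Q$ be a finite abelian extension. We prove Kato's equivariant main conjecture for $E$ over the cyclotomic $\Z_p$-extension of $F$, with no further hypothesis: $p$ may be $2$, the reduction of $E$ at $p$ is arbitrary, and $p$ may ramify in $F$ or divide $[F:\Q]$. At good primes this refines Mazur's main conjecture to a formula for Fitting ideals. In analytic rank zero it gives the $p$-part of the equivariant Birch--Swinnerton-Dyer conjecture.

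The proof deforms Kato's zeta elements to the cusps of modular curves. Its main tool is an integral description of the commutant of $\GL_2$ on the cohomology of the modular tower, valid for every $p$, which we deduce from the unbounded denominators theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an elliptic curve $E/\Q$ and a prime $p$ of good ordinary reduction, and write $\Lambda$ for the Iwasawa algebra of the cyclotomic $\Z_p$-extension $\Q_\infty/\Q$. Mazur's main conjecture \cite{Maz} compares the dual Selmer group of $E$ over $\Q_\infty$ with its $p$-adic $L$-function:
\begin{equation}\label{MC}\tag{MC}
\ch_\Lambda\bigl(\X(E/\Q_\infty)\bigr)=\bigl(\cL_p(E/\Q)\bigr).
\end{equation}
The prime $p$ is called \emph{Eisenstein} if $E$ has a rational $p$-isogeny. Let $\phi$ be the character of its kernel. For odd $p$, (\ref{MC}) was proved by Greenberg--Vatsal \cite{GV} under a parity condition on $\phi$, by Castella--Grossi--Skinner \cite{CGS} when $\phi$ is neither trivial nor cyclotomic on a decomposition group at $p$, and by Keller--Yin \cite{KY} in the remaining cases.

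This paper is about the refinement of (\ref{MC}) in which $\Q$ is replaced by any finite abelian extension $F$, and the action of the whole Galois group is taken into account. Put $F_\infty=F\Q_\infty$ and $\Lambda_F=\Z_p[[\Gal(F_\infty/\Q)]]$. Let $\Sigma$ be a finite set of primes containing $p$, the bad primes of $E$ and the primes ramified in $F$, and let $\Q_\Sigma$ be the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$. With $\tilde E$ the reduction of $E$ at $p$, let $\X^\Sigma(E/F_\infty)$ be the Pontryagin dual of
\[
{\rm Sel}^\Sigma(E/F_\infty)=\ker\Bigl(\rH^1(\Q_\Sigma/F_\infty,E[p^\infty])\to\prod_{w\mid p}\rH^1(F_{\infty,w},\tilde E[p^\infty])\Bigr),
\]
with $\Lambda_F$ acting by $(\lambda x)(s)=x(\lambda s)$. No condition is imposed at the other places of $\Sigma$, nor at infinity.

Let $\gamma^\pm$ generate $\rH_1(E(\C),\Z)^\pm$, let $\Omega^\pm_E$ be the integral over $\gamma^\pm$ of a N\'eron differential $\omega_E$, and let $\alpha_p$ be the unit root of Frobenius. The equivariant $p$-adic $L$-function is the element $\cL^\Sigma\in\Lambda_F[1/p]$ such that
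\begin{equation}\label{eq:Lp}
\cL^\Sigma(\bar\chi)=\frac{p^n}{\alpha_p^n\,\tau_\Sigma(\chi)}\cdot\frac{L_\Sigma(E,\chi,1)}{\Omega_E^{\chi(-1)}}
\end{equation}
for every finite order character $\chi$ whose conductor has $p$-part $p^n>1$. Here $L_\Sigma$ omits the Euler factors at $\Sigma$, and $\tau_\Sigma(\chi)=\sum_{a\in(\Z/M)^\times}\chi(a)e^{2\pi ia/M}$, where $M$ is the least common multiple of the conductor of $\chi$ and the primes in $\Sigma$. Let $c$ be complex conjugation and $\Delta_E$ the discriminant of $E$, and define a $\Lambda_F$-module
\[
\fI^\Sigma(E/F_\infty)=
\begin{cases}
\bigl(\cL^\Sigma\bigr)&\text{if $\Delta_E<0$,}\\
\bigl(\tfrac{1+c}{2}\cL^\Sigma,\ \tfrac{1-c}{2}\cL^\Sigma\bigr)&\text{if $\Delta_E>0$.}
\end{cases}
\]
The two formulas differ only when $p=2$ and $F$ is imaginary.

\begin{thmintro}\label{thm:A}
Let $p$ be an Eisenstein prime of good reduction for $E$, possibly $p=2$, and let $F/\Q$ be a finite abelian extension. Then $\fI^\Sigma(E/F_\infty)\subset\Lambda_F$, and
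\[
\Fitt_{\Lambda_F}\bigl(\X^\Sigma(E/F_\infty)\bigr)_\fp=\fI^\Sigma(E/F_\infty)_\fp
\]
for every height one prime $\fp$ of $\Lambda_F$. If $E(F)[p]=0$, then $\Fitt_{\Lambda_F}(\X^\Sigma(E/F_\infty))=(\cL^\Sigma)$.
\end{thmintro}

For $F=\Q$ and $p$ odd, this is (\ref{MC}) with the Euler factors at $\Sigma\smallsetminus\{p\}$ inserted on both sides. When $\Gal(F_\infty/\Q)$ has an element of order $p$, the ring $\Lambda_F$ is singular at the height one primes containing $p$. There the theorem also records congruences between the $L$-values of different twists of $E$.

Theorem~\ref{thm:A} comes from a statement that makes sense for any reduction type. To a Galois representation $T$ of rank two over a $p$-adic ring $R$ one attaches an invertible module $\Delta(T)$ over $R\,\widehat\otimes\,\Lambda$, its \emph{fundamental line}. If $T$ comes from a newform, Kato's zeta element lies in $\Delta(T)\otimes_\Lambda\Frac\Lambda$. We recall both constructions in Section~\ref{sec:lines}.

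\begin{thmintro}\label{thm:B}
Let $p$ be any Eisenstein prime for $E$, and let $F/\Q$ be a finite abelian extension. Then the zeta elements of the twists of $E$ by the characters of $\Gal(F/\Q)$ are the specializations of a basis of $\Delta\bigl(T_pE\otimes\Z_p[\Gal(F/\Q)]\bigr)$.
\end{thmintro}

\subsection{Ideas of the proof}

\subsubsection*{Zeta elements in families}
Kato's generalized main conjecture \cite[Conj.~3.2.2]{Kato93} predicts that zeta elements interpolate to a basis of the fundamental line in every $p$-adic family. Call a rank two representation $T$ over a complete local ring $R$ a \emph{modular family} if its specializations attached to newforms of weight $\geq2$ separate the elements of $R$. The ring $R$ need not be normal, or even a domain.

\begin{thmintro}\label{thm:C}
Let $(R,T)$ be a modular family with reducible residual representation. If $p=2$, assume one of the following:
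\begin{itemize}
\item[(a)] $R$ is a discrete valuation ring;
\item[(b)] every Galois element has trace in $2R$;
\item[(c)] the matrix entries of $1-c$ on $T$ generate an ideal with zero annihilator in $R/2R$.
\end{itemize}
Then $\Delta(T)$ has a unique basis specializing to Kato's zeta element at every modular point.
\end{thmintro}

Condition (b) holds in the setting of Theorem~\ref{thm:B}, and (c) holds whenever $c$ acts nontrivially on the residual representation. We have not been able to remove these conditions. For a general residually reducible family at $p=2$, our argument shows only that twice the zeta elements interpolate to an element of $\Delta(T)$.

\subsubsection*{Reduction to the cusps}
After localizing $\Lambda$ at $(p)$, the Ferrero--Washington theorem identifies the Iwasawa cohomology of a residually abelian module $M$ with $M^{c=-1}$, functorially in $M$. Kato's zeta map then becomes an endomorphism $h\cdot(1-c)$ of the integral cohomology of modular curves, where $h$ acts by a scalar on the part belonging to each newform. We must show that these scalars respect all congruences between Galois representations, including those with Eisenstein series.

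This is done by Theorem~\ref{thm:comm}: an integral endomorphism commuting with $\GL_2$ and the Hecke operators is given by a measure on the product of the Galois group with the centre. To prove it we pull \'etale cohomology classes back to the Tate curve, where they become power series modulo $p^r$-th powers. The unbounded denominators theorem \cite{CDT} shows that this loses no information.

It follows that twice the ratio between the zeta element and a basis of $\Delta(T)$ is a function of the traces and determinants of $T$. Kato's Euler system bound shows that it has no poles. It then suffices to evaluate the ratio at one Eisenstein series. There the zeta element is a residue at the cusps, equal to a Stickelberger element times a cyclotomic unit, and the classical main conjecture applies.

\subsection{Application to the equivariant Birch--Swinnerton-Dyer conjecture}

\begin{thmintro}\label{thm:D}
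Let $p$ be any Eisenstein prime for $E$, and let $F/\Q$ be a finite abelian extension with $L(E/F,1)\neq0$. Then the $p$-part of the equivariant Tamagawa number conjecture \cite[Conj.~4]{BF} holds for the pair $\bigl(h^1(E/F)(1),\Z[\Gal(F/\Q)]\bigr)$.
\end{thmintro}

\begin{proof}
We use the notation of Section~\ref{sec:lines}. Put $T=T_pE\otimes\Z_p[\Gal(F/\Q)]$ and $V=T[1/p]$. By \cite[Cor.~14.3]{Kato}, the Mordell--Weil and Tate--Shafarevich groups of $E/F$ are finite. So $\rH^2(G,V)=0$, and $\exp^*$ identifies $\rH^1(G,V)$ with $(F\otimes\Q_p)\omega_E$. The conjecture then asserts that the map $V_-\to\rH^1(G,V)$ determined by the case $n=0$ of \eqref{eq:ERL}, for the Weil restriction of $E/F$, is a basis of $\det^{-1}C(T)$. This map is the specialization at $X=0$ of the basis in Theorem~\ref{thm:B}.
\end{proof}

In particular, the $2$-part of the conjecture holds in analytic rank zero, over every abelian field, for every elliptic curve with a rational point of order two.

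\subsection{Relation to earlier work}
The equivariant conjecture was formulated with Fitting ideals, for odd $p$, by Kataoka \cite{Kataoka}, who proved one divisibility under further hypotheses. Certain quadratic twists with additive reduction at an odd Eisenstein prime are treated by Yin \cite{Yin}. For irreducible residual representations, subject to conditions at $p$, zeta elements over deformation rings were constructed by Nakamura \cite{Nak} and Colmez--Wang \cite{CW}, and cases of the main conjecture in families were proved by Fouquet--Wan \cite{FoW}.

Several ideas below are borrowed. The use of the Ferrero--Washington theorem at singular primes follows Burns--Greither \cite{BG} and, for $p=2$, Flach \cite{Flach}. Fukaya--Kato \cite{FK} viewed the Beilinson--Kato classes as a map on modular symbols and computed their residues. Our expansion at the Tate curve is a Kummer-theoretic version of the Kirillov model of \cite{CW}, which is studied there at non-Eisenstein maximal ideals. The unbounded denominators theorem is applied to roots of modular functions in \cite{RT}, in the study of rational torsion. We do not use the results of \cite{GV,CGS,KY}, nor Heegner points or Beilinson--Flach classes.

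\subsection{Outline of the paper}
Section~\ref{sec:lines} introduces fundamental lines and computes their localization at $p$. Section~\ref{sec:tower} proves a density statement for supercuspidal forms, and Section~\ref{sec:q} determines the commutant of $\GL_2$. Section~\ref{sec:BK} recalls the Beilinson--Kato classes and computes their residues. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Section~\ref{sec:fam}, and Theorem~\ref{thm:A} in Section~\ref{sec:Mazur}.

\section{Fundamental lines}\label{sec:lines}

From now on $p$ is any prime and $\Sigma$ is a finite set of primes containing $p$. Fix embeddings of $\overline\Q$ in $\C$ and $\C_p$, put $\zeta_n=e^{2\pi i/n}$, and use $(\zeta_{p^n})_n$ as a basis of $\Z_p(1)$. Let $G=\Gal(\Q_\Sigma/\Q)$, and let $G_p$ be the decomposition group at $p$. The cyclotomic character $\kappa_\Sigma$ identifies $G^{\rm ab}$ with $Z=\prod_{\ell\in\Sigma}\Z_\ell^\times$, and $\kappa$ denotes its $p$-component. Write $[a]$ for the image of $a\in Z$ in $\Gal(\Q_\infty/\Q)$. We let $\sigma\in G$ act on $\Lambda=\Z_p[[X]]$ by $[\kappa_\Sigma(\sigma)]^{-1}$. The letter $O$ denotes the ring of integers of a finite extension of $\Q_p$. For a $G$-module $M$, put
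\[
M^-=\ker(1+c),\qquad M_-=M/(1+c)M.
\]

\subsection{Determinants of cohomology}
Let $R\Gamma_c(-)$ be the fibre of $R\Gamma(G,-)\to\bigoplus_{v\in\Sigma\cup\{\infty\}}R\Gamma(\Q_v,-)$. For a finite $p$-primary $G$-module $M$, put
\[
C(M)=R\Gamma_c(M^\vee(1))^\vee[-3],
\]
and extend this to compact modules by inverse limits. By Poitou--Tate duality, $C(M)$ has cohomology only in degrees $0,1,2$, equal to $\rH^i(G,M)$ for $i=0,1$. There is also an exact sequence
\begin{equation}\label{eq:PT}
0\to{\rm Sha}^1(M^\vee(1))^\vee\to\rH^2(C(M))\to M_-\oplus\bigoplus_{\ell\in\Sigma}\rH^2(\Q_\ell,M)\to M(-1)_G\to0,
\end{equation}
where ${\rm Sha}^1$ denotes the classes that are trivial at $\Sigma\cup\{\infty\}$. For finite $M$, Tate's formulas show that $C(M)$ has trivial Euler characteristic.

A \emph{family} $(R,T)$ consists of a complete Noetherian local $\Z_p$-algebra $R$ with finite residue field and a free $R$-module $T$ of rank two, with a continuous $G$-action for which $c$ has trace $0$ and determinant $-1$. The complex $C(T\widehat\otimes\Lambda)$ is perfect over $R[[X]]$ and commutes with base change. The \emph{fundamental line} is
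\[
\Delta(T)={\det}^{-1}_{R[[X]]}\,C(T\widehat\otimes\Lambda).
\]
This extends to finite products of local rings. We suppress the signs of the determinant formalism, which are constant in a family. If $R=O$, $V=T[1/p]$, and $\rH^2(G,T\otimes\Lambda)$ is torsion, then \eqref{eq:PT} gives
\begin{equation}\label{eq:Hom}
\Delta(T)\otimes_\Lambda\Frac\Lambda=\Hom_O\bigl(V_-,\rH^1(G,T\otimes\Lambda)\otimes_\Lambda\Frac\Lambda\bigr).
\end{equation}

\subsection{Kato's zeta elements}
Let $f$ be a newform of weight $k\geq2$ whose level is divisible only by primes of $\Sigma$, and let $V(f)$ be its $p$-adic representation, normalized as in \cite{Kato}. We call $(O,T)$ \emph{modular} if $V=T[1/p]$ is a Tate twist of some $V(f)$. A \emph{modular point} of a family $(R,T)$ is a continuous homomorphism $R\to O$ such that $T\otimes_RO$ is modular. The family is \emph{modular} if the kernels of its modular points have zero intersection.

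For modular $T$, we take the zeta map of \cite[Thm.~12.5(1)]{Kato}, twist it, corestrict it to $\Q_\infty$, and multiply it by the Euler factors at $\Sigma\smallsetminus\{p\}$. This gives a nonzero linear map
\[
\bz_V:V_-\to\rH^1(G,T\otimes\Lambda)[1/p].
\]

\begin{thm}[Kato]\label{thm:Kato}
Let $T$ be modular. Then $\rH^2(G,T\otimes\Lambda)$ is torsion, and $\rH^1(G,T\otimes\Lambda)[1/p]$ is free of rank one over $O[[X]][1/p]$. If $f$ has weight two and is supercuspidal at $p$, then $\bz_V\in\Delta(T)_\fp$ under \eqref{eq:Hom}, for every height one prime $\fp$ not containing $p$.
\end{thm}

\begin{proof}
See \cite[Thms.~12.4 and 12.5(3)]{Kato}. The local term in the latter vanishes because $f$ has potentially good reduction. Passing from $\Z[1/p]$ to $\Z[1/\Sigma]$ multiplies the characteristic ideal of $\rH^2$ by the same Euler factors as the zeta element.
\end{proof}

In weight two, Kato's characterization of $\bz_V$ can be stated as follows. Let $J/\Q$ be an abelian variety with good reduction outside $\Sigma$ that is isogenous to a product of quotients of Jacobians $J_1(N)$. By linearity, $\bz_V$ is defined for $V=\rH^1_{\text{\'et}}(J_{\overline\Q},\Q_p(1))$. For $v\in\rH^1(J(\C),\Q)$, the dual exponential of the $n$-th layer of $\bz_V(2\pi i\,v)$ is an element $\omega_n\in\rH^0(J,\Omega^1)\otimes\Q_n$, and
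\begin{equation}\label{eq:ERL}
\sum_{\sigma\in\Gal(\Q_n/\Q)}\nu(\sigma)\,{\rm per}(\sigma\omega_n)^+=L_\Sigma(\nu)\cdot v^+
\end{equation}
for all characters $\nu$ of $\Gal(\Q_n/\Q)$. Here ${\rm per}$ is the period map, $x^+=\frac{1+c}2x$, and $L_\Sigma(\nu)$ acts on the $V(f)$-isotypic part by $L_\Sigma(f^*,\nu,1)$, with $f^*$ the conjugate form. These values are nonzero for almost all $\nu$ by Rohrlich's theorem \cite[Thm.~13.5]{Kato}. Hence \eqref{eq:ERL} determines $\bz_V$.

\subsection{Localization at $p$}\label{ss:loc}
Fix a finite abelian extension $F_0\subset\Q_\Sigma$ of $\Q$, of degree prime to $p$ and containing $\mu_p$. Let $G'$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $F_0$ in $\Q_\Sigma$, and put $\cR=\Z_p[[G']]$. Any residually reducible family is an $\cR$-module for a suitable $F_0$.

For a compact $\Z_p$-module $B$, put
\[
B_\Omega=\Bigl\{\sum_{n\in\Z}b_nX^n:\ b_n\in B,\ b_n\to0\text{ as }n\to-\infty\Bigr\}.
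\]
Thus $\Omega=(\Z_p)_\Omega$ is the completion of $\Lambda_{(p)}$. For a compact $\cR$-module $M$, put
\[
\bH(M)=\varprojlim_{M'}\rH^1(G,M'\otimes\Lambda)[1/X],
\]
where $M'$ runs over the finite quotients of $M$. If $M$ is finitely generated over $\Z_p$, this is $\rH^1(G,M\otimes\Lambda)\otimes_\Lambda\Omega$.

\begin{prop}\label{prop:alg}
There exist:
\begin{itemize}
\item[(a)] bases $b(T)$ of $\Delta(T)$, for the families that are $\cR$-modules, compatible with base change;
\item[(b)] an isomorphism $\beta:M^-_\Omega\to\bH(M)$, natural in the compact $\cR$-module $M$;
\item[(c)] a unit $\bu\in\cR_\Omega$ such that, when $R=O$, the element $\det(\bu\mid T)\,b(T)$ corresponds to $\beta\circ(1-c)$ under the extension of \eqref{eq:Hom} to $\Omega[1/p]$.
\end{itemize}
\end{prop}

\begin{proof}
Computed with cochains, $C(M)$ is a bounded above complex of exact functors of $M$. So $C(M)=P^\bullet\widehat\otimes_\cR M$ for a complex $P^\bullet$ of projective compact right $\cR$-modules, which up to homotopy we may take to be minimal. Then $P^i\widehat\otimes S=\rH^i(C(S))$ for simple $S$. Hence $P^i$ is finitely generated, and zero unless $i\in\{0,1,2\}$. The Euler characteristic formula gives $P^1\simeq P^0\oplus P^2$, and a choice of this isomorphism defines $b(T)$.

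Each $P^i$ is a sum of modules $e\cR$, with $e$ an idempotent in the group ring of a lift of $\Gal(F_0/\Q)$ to $G'$. This lift acts trivially on $\Lambda$. So $C(M\widehat\otimes\Lambda)$ has terms $(P^i\otimes M)[[X]]$, and its differentials are matrices over $\cR[[X]]$. Let $P_\Omega^\bullet$ be the resulting complex over $\cR_\Omega$. This ring is semiperfect, with semisimple quotient $\F_p((X))[\Gal(F_0/\Q)]$.

Let $M$ be finite. It becomes trivial over a finite Galois $p$-extension of $F_0(\mu_{2p})$, whose cyclotomic $\mu$-invariant vanishes by \cite{FW,Iwa}. Hence ${\rm Sha}^1(\Q_\infty,M^\vee(1))$ is finite. The groups $\rH^2(\Q_\ell,M\otimes\Lambda)$ and $(M\otimes\Lambda)(-1)_G$ are finite as well. Passing to the limit in \eqref{eq:PT} gives
\[
\rH^2(P^\bullet_\Omega)=\cR_\Omega/(1+c)\cR_\Omega.
\]
Since $\rH^0(G,S\otimes\Lambda)=0$ for simple $S$, the first differential of $P_\Omega^\bullet$ is split injective. Thus $P^\bullet_\Omega$ is homotopy equivalent to a projective presentation of $\cR_\Omega/(1+c)\cR_\Omega$ whose two terms are isomorphic. Any projective presentation is the sum of the minimal one, a contractible complex, and a complex $[P\to0]$, with $P$ determined by the Euler characteristic. So there is a homotopy equivalence
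\[
\bigl[\cR_\Omega\xrightarrow{\,1+c\,}\cR_\Omega\bigr]\longrightarrow P_\Omega^\bullet,
\]
with source in degrees $1$ and $2$, that induces the identity on $\rH^2$. On $\rH^1$ it gives $\beta$.

The torsion of this equivalence is a class in $K_1(\cR_\Omega)$, which is represented by a unit since $\cR_\Omega$ is semilocal. So for a suitable unit $\bu$, the equivalence carries the canonical basis of $\det^{-1}[T_\Omega\xrightarrow{1+c}T_\Omega]$ to $\det(\bu\mid T)b(T)$. When $R=O$, the operator $1+c$ is $2$ on the line $V^+$ and $0$ on the line $V^-$. The canonical basis therefore corresponds to twice the natural isomorphism $V_-\to V^-$, which is $1-c$.
\end{proof}

\section{The modular tower}\label{sec:tower}

\subsection{Cohomology of modular curves}\label{ss:tower}
Below, $L\geq3$ runs over the integers whose set of prime factors is $\Sigma$. Let $Y(L)/\Q$ classify elliptic curves with a basis $(e_1,e_2)$ of the $L$-torsion. Put
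\[
H_L=\rH^1_{\text{\'et}}(Y(L)_{\overline\Q},\Z_p(1)),\qquad H=\varinjlim H_L,\qquad\wH=\varprojlim H_L,
\]
with the limits taken along pullbacks and traces. The group $\GL_2(\prod_{\ell\in\Sigma}\Q_\ell)$ acts on $H$. For $a,b\in Z$, let $t_{a,b}$ be the pullback along $(e_1,e_2)\mapsto(ae_1,be_2)$.

Put $\cG=G\times Z$. We let $z\in Z$ act on $H$ and $\wH$ by $t_{z,z}^{-1}$, and on a family $T$ through the character $\kappa^{-1}\det T$ of $G^{\rm ab}=Z$. Define an anti-involution of $\Z_p[[\cG]]$ by
\[
(\sigma,z)^*=\kappa(\sigma)\cdot(\sigma^{-1},z\kappa_\Sigma(\sigma)).
\]
On a family, $x^*$ acts as the adjugate of $x$. So $x+x^*$ and $xx^*$ act as the trace and the determinant of $x$. If $\sigma$ is an arithmetic Frobenius at $\ell\notin\Sigma$, the Eichler--Shimura relation says that $\sigma+\sigma^*$ acts on $H_L$ as the Hecke correspondence $T_\ell$.

Let $H_L^\circ$ be the sum of the localizations of $H_L$ at the maximal ideals of the Hecke algebra that contain $\sigma+\sigma^*-2$ and $\sigma\sigma^*-1$ for all $\sigma\in\Gal(\Q_\Sigma/F_0)$. Such $\sigma$ act unipotently on $H_L^\circ/p$, so $H_L^\circ$ is an $\cR$-module. These submodules define direct summands $H^\circ\subset H$ and $\wH^\circ\subset\wH$. If a family $T$ is an $\cR$-module, the same elements act topologically nilpotently on it. Hence every continuous $\cG$-map $\wH\to T$ factors through $\wH^\circ$.

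The space $H\otimes\overline\Q_p$ is the direct sum of an Eisenstein part, on which the residue map is injective, and the spaces $V_f\otimes\pi_f$. Here $f$ runs over the weight two newforms of level supported on $\Sigma$, $V_f=V(f)(1)$, and $\pi_f=\bigotimes_{\ell\in\Sigma}\pi_{f,\ell}$ is irreducible and generic. Let $\Hsc$ be the intersection of $H^\circ$ with the sum of those $V_f\otimes\pi_f$ for which $\pi_{f,p}$ is supercuspidal.

\subsection{Density of supercuspidal forms}

\begin{lemma}\label{lem:dense}
Let $y=(y_L)\in\wH^\circ$. If every $y_L$ has zero projection to $\Hsc[1/p]$, then $y=0$. In particular, an element of $\Z_p[[\cG]]$ that kills $\Hsc$ also kills $\wH^\circ$.
\end{lemma}

\begin{proof}
The covering $Y(Lp)\to Y(L)$ has group $B\simeq M_2(\F_p)$. The characters of $B$ are $x\mapsto\zeta_p^{\tr(\xi x)}$, for $\xi\in M_2(\F_p)$. Take the sum of the idempotents of those $\xi$ whose characteristic polynomial is irreducible, and rescale it to an element $e\in\Z_p[B]$ that is nonzero modulo $p$. A character of $B$ occurring in a principal series of $\GL_2(\Q_p)$ is trivial on a conjugate of the nilpotent upper triangular matrices, so its $\xi$ has an eigenvector over $\F_p$. Thus $e$ kills the Eisenstein part, and the part of every form that is not supercuspidal at $p$. Hence $ey_{Lp}=0$.

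Every nonzero ideal of $\F_p[B]$ contains the norm element $N_B$. So $N_B=x_1e+px_2$ with $x_i\in\Z_p[B]$, and in $H$ we get
\[
y_L=N_By_{Lp}=px_2y_{Lp}.
\]
By iteration, $y_L\in p^nH$ for all $n$. On each component of $Y(L)_{\overline\Q}$, the class $y_L$ is therefore a homomorphism $\Gamma(L)\to\Z_p$ that extends continuously to an open subgroup of $\prod_{\ell\in\Sigma}\SL_2(\Z_\ell)$. Such a subgroup has finite abelianization, so $y_L=0$.
\end{proof}

\section{A $q$-expansion principle for \'etale cohomology}\label{sec:q}

\subsection{Expansion at the Tate curve}
Let $\cO$ be the ring of integers of $\C_p$. The multiplicative group $\cU_L=1+q^{1/L}\cO[[q^{1/L}]]$ is a torsion-free, $p$-adically complete $\Z_p$-module. It is saturated in $\cU=\bigcup_L\cU_L$.

Let $K/\Q_p(\mu_L)$ be finite, and put $t=q^{1/L}$. The ring $\cO_K[[t]][1/p,1/t]$ is a principal ideal domain, with unit group $K^\times\times t^\Z\times(1+t\cO_K[[t]])$. The Tate curve with the basis $(t,\zeta_L)$ is a point of $Y(L)$ with values in this ring. Pull a class in $\rH^1(Y(L)_K,\mu_{p^r})$ back to this point, apply Kummer theory, and project to the last factor. In the limit over $K$, $r$ and $L$ we obtain a linear map
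\[
\bq:H\to\cU,\qquad\log\bq(x)=\sum_{r\in\Z[1/\Sigma],\ r>0}b_r(x)q^r.
\]
We set $b_r=0$ for all other $r$. Let $\psi_\ell$ be the character of $\Q_\ell/\Z_\ell$ with $\psi_\ell(\ell^{-n})=\zeta_{\ell^n}$.

\begin{lemma}\label{lem:q}
The map $\bq$ has the following properties.
\begin{itemize}
\item[(i)] For $\ell\in\Sigma$, the unipotent subgroup $\{n(s):s\in\Q_\ell\}$ of $\GL_2(\Q_\ell)$ fixing $e_2$ satisfies $b_r(n(s)x)=\psi_\ell(sr)b_r(x)$. There is a diagonal element $\varphi$, whose components at $\ell\neq p$ lie in $\GL_2(\Z_\ell)$, such that $b_r(\varphi x)=b_{pr}(x)$.
\item[(ii)] For $\tau\in G_p$, we have $\bq(t_{1,\kappa_\Sigma(\tau)}\tau x)=\tau(\bq(x))$.
\item[(iii)] For $\ell\notin\Sigma$, we have $b_r(t_{\ell,\ell}T_\ell x)=b_{r/\ell}(t_{1,\ell}x)+\ell\,b_{\ell r}(t_{\ell,1}x)$.
\end{itemize}
\end{lemma}

\begin{proof}
The substitutions $q^r\mapsto\psi_\ell(sr)q^r$ and $q^r\mapsto q^{r/p}$ replace the Tate curve by an isogenous one. They change its level structure by $e_1\mapsto e_1+se_2$ and $e_1\mapsto p^{-1}e_1$ respectively, which gives (i). Acting on coefficients by $\tau$ replaces $e_2$ by $\kappa_\Sigma(\tau)e_2$, which gives (ii). The quotients of the Tate curve by its subgroups of order $\ell$ are the Tate curve with parameter $q^\ell$ and basis $(t^\ell,\zeta_L^\ell)$, and the Tate curves with parameter $t_1^L$ and basis $(t_1^\ell,\zeta_L)$, where $t_1$ runs over the $\ell$-th roots of $t$. Summing over them gives (iii).
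\end{proof}

\subsection{Witt vectors}
Let $\cC$ be the group of sequences $(b_j)_{j\in\Z}$ in $\C_p$ that vanish for $j\ll0$ and for which $\exp(\sum_jb_jq^{p^j})$ has coefficients in $\cO$. It is torsion-free and $p$-adically separated. By the Artin--Hasse decomposition, a series with constant term $1$ is integral if and only if each of its $p$-typical parts is. So for each rational $m>0$ with $\ord_pm=0$ we have a map
\[
a_m:H\to\cC,\qquad a_m(x)=(b_{mp^j}(x))_j,
\]
and $\bq(x)\in p\,\cU$ if and only if $a_m(x)\in p\,\cC$ for all $m$.

Let $A=W(\cO^\flat)$, with Frobenius $\varphi$ and Fontaine's map $\theta:A\to\cO$, and put $\varepsilon=(\zeta_{p^n})_n\in\cO^\flat$. Let $\fm\subset A$ be the ideal generated by the Teichm\"uller lifts of the non-units of $\cO^\flat$, so that $\fm^2=\fm$. Define
\[
(\lambda b)_j=\theta(\varphi^j\lambda)\,b_j\quad(\lambda\in A),\qquad(\varphi b)_j=b_{j+1}.
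\]

\begin{lemma}\label{lem:Witt}
These formulas make $\cC$ an $A[\varphi^{\pm1}]$-module, with the following properties.
\begin{itemize}
\item[(i)] No nonzero element of $\cC/p^r$ is killed by $\fm$.
\item[(ii)] There is a submodule $Q\supset\fm\cC$, with $Q\neq pQ$ and $\cC/Q$ torsion-free, such that the following holds. If $\cW$ is an abelian group killed by a power of $p$, then every $A[\varphi^{\pm1}]$-submodule of $\cW\otimes Q$ equals $\cW'\otimes Q$ for a subgroup $\cW'\subset\cW$.
\end{itemize}
\end{lemma}

\begin{proof}
The sequences supported on $j\geq0$ form a copy of $W(\cO)$, with ghost components $p^jb_j$. The group $\cC$ is the union of the saturated subgroups $\varphi^nW(\cO)$. On $W(\cO)$ the action of $A$ is through the homomorphism $A\to W(\cO)$ with ghost components $\theta\varphi^j$. By \cite[\S3.2 and Lem.~3.23]{BMS}, this homomorphism has kernel $([\varepsilon]-1)$, its cokernel is killed by $\fm$, and it maps onto each $W_n(\cO)$ with principal kernel.

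So $W(\cO)/p$ embeds in a product of quotients of $\cO^\flat$ by principal ideals. These have no nonzero element killed by $\fm$. This proves (i) for $r=1$, and the general case follows by d\'evissage.

Let $\mathbf e\in W(\cO)$ be the identity element, and put $Q=\bigcup_n\varphi^n(A\mathbf e)$. Then $\fm\cC\subset Q$. Comparing ghost components gives $\varphi^{-1}\mathbf e=\frac{[\varepsilon]-1}{[\varepsilon^{1/p}]-1}\mathbf e$. Hence
\[
Q\simeq\bigcup_n([\varepsilon^{p^n}]-1)^{-1}A/A,\qquad Q/p\simeq\C_p^\flat/\cO^\flat,
\]
compatibly with $\varphi$. The module $\C_p^\flat/\cO^\flat$ is simple over $\cO^\flat[\varphi^{\pm1}]$. Its $\cO^\flat$-linear endomorphisms are given by elements of $\cO^\flat$, and those commuting with $\varphi$ form $\F_p$. The nonzero map $Q/p\to\cC/p$ is therefore injective, so $\cC/Q$ is torsion-free.

Let $S\subset\cW\otimes Q$ be a submodule, and put $\cW'=\{w:w\otimes Q\subset S\}$. Dividing by $\cW'$, we may assume $\cW'=0$. If $S\neq0$, then $S$ meets $\cW[p]\otimes Q/p$. This is a sum of copies of a simple module with endomorphism ring $\F_p$. So $S$ contains $w\otimes Q$ for some $w\neq0$, a contradiction.
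\end{proof}

\subsection{Injectivity}
Let $H'\subset\Hsc$ consist of the vectors that are fixed by $t_{a,1}$ whenever $a_p=1$, and that for each $\ell\in\Sigma\smallsetminus\{p\}$ are fixed by $n(\Z_\ell)$ and killed by $\sum_{s\in\ell^{-1}\Z_\ell/\Z_\ell}n(s)$. This submodule is saturated in $H$. It is stable under $\cG$, $\GL_2(\Q_p)$, $\varphi$ and all the $t_{a,b}$. We have
\[
H'\otimes\overline\Q_p=\bigoplus_fV_f\otimes\pi_f',
\]
where $\pi'_f\neq0$ for each $f$ occurring in $\Hsc$, because the Kirillov model of $\pi_{f,\ell}$ contains all locally constant functions on $\Z_\ell^\times$.

By Lemma~\ref{lem:q}(i), $a_m$ vanishes on $H'$ unless $m$ is an integer prime to $\Sigma$. Lemma~\ref{lem:q}(ii) becomes
\begin{equation}\label{eq:Gal}
a_1\bigl(t_{\kappa(\tau)^{-1},1}\,\tilde\tau x\bigr)=\tau(a_1(x))\qquad(x\in H',\ \tau\in G_p),
\end{equation}
where $\tilde\tau=(\tau,\kappa_\Sigma(\tau)^{-1})\in\cG$.

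\begin{thm}[Calegari--Dimitrov--Tang {\cite[Thm.~1.0.1]{CDT}}]\label{thm:CDT}
Consider a modular function for a finite index subgroup of $\SL_2(\Z)$, holomorphic on the upper half plane and meromorphic at the cusps. If its Fourier coefficients at $\infty$ are rational with bounded denominators, then it is invariant under a congruence subgroup.
\end{thm}

\begin{prop}\label{prop:inj}
Let $x\in H'/p$. If $a_1(gx)=0$ in $\cC/p$ for all $g\in\cG$, then $x=0$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the space of such $x$. It is stable under $\cG$, hence under the $T_\ell$. By \eqref{eq:Gal} it is stable under $t_{a,1}$ for $a\in\Z_p^\times$, hence under all $t_{a,b}$. Lemma~\ref{lem:q}(iii) and induction on $m$ now show that every $a_m$ vanishes on $\mathcal K$. So $\bq(\mathcal K)=0$ in $\cU/p$.

Let $x\in\mathcal K$ come from $\rH^1(Y(L)_{\overline\Q},\mu_p)$. On the component containing the Tate point, represent $x$ by a regular function $g$ whose divisor is divisible by $p$. We scale $g$ so that its expansion is $t^wg_0$, with $t=q^{1/L}$ and $g_0\in1+tK[[t]]$ for a number field $K$. The series $g_0$ has bounded denominators. For $\sigma\in G_\Q$, the function $g^\sigma$ with the conjugate expansion represents $t_{1,\kappa_\Sigma(\sigma)}\sigma x$, which again lies in $\mathcal K$.

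We claim that $g_0^{1/p}\in1+tK[[t]]$ has bounded denominators. Let $v$ be a finite place of $K$. The divisor of $g_0$ in the principal ideal domain $\cO_{K_v}[[t]]\otimes\Q$ is divisible by $p$. So $g_0=ug_1^p$, with $g_1$ in this ring and $u\in1+t\cO_{K_v}[[t]]$, and for almost all $v$ we may take $g_1=1$. If $v\nmid p$, then $u^{1/p}$ is integral by the binomial theorem. If $v\mid p$, it is integral because $\bq$ kills $t_{1,\kappa_\Sigma(\sigma)}\sigma x$ for every $\sigma$. This proves the claim.

The function $g^{1/p}$ and its conjugates $(g^\sigma)^{1/p}$ are holomorphic on the upper half plane, and modular for subgroups of finite index. Apply Theorem~\ref{thm:CDT} to ${\rm Tr}_{K/\Q}(\lambda g^{1/p})$, for $\lambda$ in a basis of $K$. It shows that $g^{1/p}$ is invariant under a congruence subgroup. For $\ell\neq p$, the group $\SL_2(\Z_\ell)$ has no quotient of order $p$, so we may take the level of this subgroup to be supported on $\Sigma$. Thus $x$ vanishes in the limit on the component in question. The same is true of each $t_{a,b}x$, and these operators permute the components transitively. Hence $x=0$.
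\end{proof}

Fix $r\geq1$, and let $\cW$ be the group of locally constant functions $\cG\to\Z/p^r$. Let $A_0=\Z_p[\Q_p]$ act on $H'$ through $s\mapsto n(s)$, and map to $A$ by $s\mapsto[\varepsilon^s]$. By Lemma~\ref{lem:q}(i), the map $x\mapsto(g\mapsto a_1(gx))$ extends to an $A[\varphi^{\pm1}]$-linear map
\[
\Phi:A\otimes_{A_0}H'/p^r\longrightarrow\cW\otimes\cC.
\]

\begin{lemma}\label{lem:almost}
The kernel of $\Phi$ is killed by $\fm$.
\end{lemma}

\begin{proof}
Since $H'$ and $\cC$ are torsion-free and $\fm^2=\fm$, d\'evissage reduces us to $r=1$. Let $K$ be the tilt of the completion of $\Q_p(\mu_{p^\infty})$. Its absolute Galois group is $\mathcal H=\Gal(\overline\Q_p/\Q_p(\mu_{p^\infty}))$. We have $\cO_K/(\varepsilon^{p^n}-1)=\F_p[\Q_p/p^n\Z_p]$. So $H'/p$ is a torsion $\cO_K$-module, and the source of $\Phi$ is $\cO^\flat\otimes_{\cO_K}H'/p$. Let $\mathcal H$ act semilinearly on the target by $(\tau w)(g)=\tau(w(\tilde\tau^{-1}g))$. By \eqref{eq:Gal}, it fixes $\Phi(x)$ for every $x\in H'/p$.

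Suppose that $\sum_i\lambda_i\Phi(x_i)=0$, with $\lambda_i\in\cO^\flat$ and $x_i\in H'/p$. As the $x_i$ are torsion, we may assume that the $\lambda_i$ lie in a finite Galois extension $K'/K$. Multiply the relation by $y\in\cO_{K'}$ and sum its conjugates. Proposition~\ref{prop:inj} then gives
\[
\sum_i{\rm Tr}_{K'/K}(y\lambda_i)\,x_i=0.
\]
Clearing denominators in a pair of dual bases gives $0\neq\varpi\in\cO_K$ and $y_j,y_j'\in\cO_{K'}$ such that $\varpi\lambda=\sum_j{\rm Tr}(y_j\lambda)y_j'$ for all $\lambda\in K'$. Since $K'$ is perfect, we may replace $\varpi,y_j,y_j'$ by their $p^n$-th roots. Hence $\varpi^{1/p^n}\sum_i\lambda_i\otimes x_i=0$ for all $n$, as required.
\end{proof}

\subsection{The commutant of $\GL_2$}

\begin{thm}\label{thm:comm}
Let $\Upsilon$ be an endomorphism of the $\Z_p$-module $\Hsc$ that acts on each $V_f\otimes\pi_f$ as $\Upsilon_f\otimes1$, for some $\Upsilon_f\in\End(V_f)$. Then $\Upsilon$ is induced by an element of $\Z_p[[\cG]]$.
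\end{thm}

\begin{proof}
The operator $\Upsilon$ preserves $H'$ and commutes with $A_0$ and $\varphi$. Fix $r$, and consider
\[
S=\fm\cdot\bigl\{(\Phi(y),\Phi(\Upsilon y)):y\in A\otimes_{A_0}H'/p^r\bigr\}\subset(\cW\oplus\cW)\otimes Q.
\]
By Lemma~\ref{lem:Witt}(ii), $S=\cW'\otimes Q$ for a subgroup $\cW'\subset\cW\oplus\cW$. If $\Phi(y)=0$, then $\fm y=0$ by Lemma~\ref{lem:almost}, and so $\Phi(\Upsilon y)=0$ by Lemma~\ref{lem:Witt}(i). Hence $\cW'$ meets $0\oplus\cW$ trivially. It is therefore the graph of a homomorphism $\Upsilon'$ from a subgroup of $\cW$ to $\cW$.

The functional $w\mapsto(\Upsilon'w)(1)$ extends to a homomorphism $\cW\to\Z/p^r$, that is, to a measure $\mu_r\in(\Z/p^r)[[\cG]]$. The functional $(w,w')\mapsto w'(1)-\mu_r(w)$ kills $\cW'$, and hence $S$. Thus for $x\in H'$, the element $a_1(\Upsilon x)-a_1(\mu_rx)$ of $\cC/p^r$ is killed by $\fm$, and so it is zero. By compactness of $\Z_p[[\cG]]$, there is a single $\mu\in\Z_p[[\cG]]$ such that
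\[
a_1\bigl((\Upsilon-\mu)x\bigr)=0\qquad\text{for all }x\in H'.
\]

For each $f$, the image of $\Upsilon_f-\mu$ lies in $\{v\in V_f:a_1(v\otimes\pi_f')=0\}$. This subspace is $G_p$-stable by \eqref{eq:Gal}, and it is not all of $V_f$ by Proposition~\ref{prop:inj}. Since $\pi_{f,p}$ is supercuspidal, the Weil--Deligne representation of $V_f|_{G_p}$ is irreducible \cite{Saito}, and so is $V_f|_{G_p}$. The subspace is therefore zero, and $\Upsilon=\mu$.
\end{proof}

\section{Beilinson--Kato classes}\label{sec:BK}

\subsection{Reciprocity laws}
Let $d>1$ be an integer prime to $6$ and to $\Sigma$. The symbols of Siegel units
\[
z_L=\{{}_dg_{1/L,0},\,{}_dg_{0,1/L}\}\in K_2(Y(L))
\]
are norm compatible \cite[Prop.~2.3]{Kato}, and their Chern classes give a class $z\in\rH^1(G,\wH(1))$. Let $\delta_L\in H_L$ be Poincar\'e dual to the path from $0$ to $\infty$. These classes form an element $\delta\in\wH$. By Manin's theorem \cite{Manin}, $\delta_L$ generates $H_L$ over $\Z_p[\GL_2(\Z/L)]$.

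The Weil pairing labels the geometric components of the tower by $Z$, with $\delta$ on the component labelled $1$. Given a continuous character $\vartheta$ of $Z$, multiplication by $\vartheta(i)$ on the $i$-th component is a $G$-map from $\wH$ to its twist by $\vartheta$. Applying this to $z$ with $\vartheta(i)=i_p^{-1}[i]^{-1}$, and to $(d^2-dt_{d,1})(d^2-dt_{1,d})\delta$ with $\vartheta(i)=[i]^{-1}$, we obtain
\[
\cZ\in\rH^1(G,\wH\widehat\otimes\Lambda),\qquad\bdelta\in\wH\widehat\otimes\Lambda.
\]
Write $\cZ_L$ and $\bdelta_L$ for their images at level $L$. If $d\equiv1\pmod L$, then
\[
\bdelta_L=\lambda_d\,\delta_L,\qquad\text{where }\lambda_d=(d^2-d[d])^2\in\Omega^\times.
\]

\begin{thm}[Kato]\label{thm:rec}
The identity $m(\cZ)=\bz_V(m(\bdelta))$ holds in the following two cases.
\begin{itemize}
\item[(a)] $V=V_f$ for a newform $f$ of weight two, and $m$ is any $G$-map $H_L\to V$.
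\item[(b)] $V=T[1/p]$ for any modular $T$, and $m:\wH\to T$ is a suitable continuous $\cG$-map. Here $m$ and $d$ can be chosen so that $m(\bdelta)$ is nonzero in $V_-\otimes\Lambda$.
\end{itemize}
\end{thm}

\begin{proof}
(a) The $n$-th layers of $\cZ_L$ and $\bdelta_L$ are obtained by pushing forward along $Y(L')\to Y(L)\otimes\Q_n$, for $L'$ sufficiently divisible. By \cite[Thms.~4.6 and 9.5]{Kato} with $(k,r,r')=(2,1,1)$, the dual exponential of the class at level $L'$ is a rational modular form. The $+$ part of its period is the value at $s=1$ of the operator-valued zeta function $\sum_{(n,L')=1}T(n)\,t_{n,1}^{-1}\,n^{-s}$, applied to the $+$ part of $(d^2-dt_{d,1})(d^2-dt_{1,d})\delta_{L'}$. So the cuspidal projection of $\cZ_L$ satisfies the equations \eqref{eq:ERL} that characterize the image of $\bdelta_L$ under the zeta map. Finally, $m$ factors through the cuspidal projection.

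(b) Let $V=V(f)(k-r)$, with $f$ of level $N_f$, and take $d\equiv1\pmod{N_f}$. Choose $\xi\in\SL_2(\Z)$ and $1\leq j\leq k-1$. Let $m$ be the moment map of \cite[\S\S8.4, 8.9]{Kato}: apply $\xi^*$, take the cup product with $e_1^{j-1}e_2^{k-j-1}$ and a power of the Weil pairing, take the trace to $Y_1(N_f)$, and project to $V$. We rescale $m$ to land in $T$. The centre acts on the target through $z\mapsto z_p^{k-2r}$ times the diamond operators, which is $\kappa^{-1}\det V$, so $m$ is $\cG$-equivariant. By construction, $m(\cZ)$ is Kato's class attached to $(f,j,\xi)$, and $m(\bdelta)$ is his modular symbol $\delta(f,j,\xi)$ times the nonzero factor
\[
(d^2-d^{1+r-j}[d])(d^2-d^{1+r+j-k}[d]).
\]
The identity is then the formula by which $\bz_V$ is constructed: see \cite[Lem.~13.10(2)]{Kato}, and \cite[Prop.~8.12]{Kato} for the additional Euler factors. (This formula also fixes our convention for the sign of $\bz_V$.) The symbols $\delta(f,j,\xi)$ span $V$ by \cite[Thm.~13.6]{Kato}, so one of them is nonzero in $V_-$.
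\end{proof}

\subsection{Residues at the cusps}
Let $\chi,\psi:Z\to O^\times$ be odd characters. For $p$ odd we assume that they have order prime to $p$. For $p=2$ we assume that each is a character of odd order times the character $\omega$ of conductor $4$. Consider the family
\[
T_0=O(\chi)\oplus O(\kappa\psi).
\]
Let $\Theta\in\Frac O[[X]]$ be the Stickelberger element, with $\Theta(\nu)=L_\Sigma(\psi\nu^{-1},0)$ for finite order characters $\nu$. Let $\bc\in\rH^1(G,O(\chi)\otimes\Lambda)$ be the image of the cyclotomic units $(1-\zeta_L)_L\in\rH^1(G,\Z_p[[Z]](1))$ under the character $b\mapsto\chi(b)b_p^{-1}[b]^{-1}$. We use the following classical results.

\begin{thm}\label{thm:classical}
With this notation:
\begin{itemize}
\item[(i)] Under \eqref{eq:Hom}, the map $1\mapsto\Theta\bc$ generates $\Delta(T_0)_\fp$ for every height one prime $\fp$ not containing $p$.
\item[(ii)] $\Theta\in2O_\Omega^\times$, and there is a linear map $\rH^1(G,O(\chi)\otimes\Lambda)\otimes_\Lambda\Omega\to O_\Omega$ sending $\bc$ into $2O_\Omega^\times$.
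\end{itemize}
\end{thm}

\begin{proof}
Part (i) is the product of the two forms of the cyclotomic main conjecture: the one with Stickelberger elements for $O(\kappa\psi)$, and the one with cyclotomic units for $O(\chi)$. See \cite{MW,Wiles}, and \cite{BG,Flach} for the formulation with determinants. The map in (ii) is localization at $p$ followed by the Coleman map. It sends $\bc$ to a $\Sigma$-imprimitive Kubota--Leopoldt function. Such a function, like $\Theta$, is twice an element with zero $\mu$-invariant \cite{FW}.
\end{proof}

Let $\partial$ be the residue map from $H_L$ to the free $\Z_p$-module on the cusps.

\begin{prop}\label{prop:res}
Assume $d\equiv1\pmod L$.
\begin{itemize}
\item[(a)] If $x\in\Z_p[\GL_2(\Z/L)]$ satisfies $\partial(x\delta_L)=0$, then $\partial(x\cZ_L)$ is $\Lambda$-torsion.
\item[(b)] If $\chi$ and $\psi$ are defined modulo $L$, there is a $\cG$-map $m:H_L\to O(\chi)\subset T_0$ such that $m(\bdelta)=\pm\lambda_d$, and $2m(\cZ)=\pm\lambda_d\Theta\bc$ modulo $\Lambda$-torsion.
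\end{itemize}
\end{prop}

\begin{proof}
Let $\infty_{a,b}$ be the cusp given by the Tate curve with basis $(q^{a/L},\zeta_L^b)$, for $(a,b)\in((\Z/L)^\times)^2/\pm1$. We call these cusps \emph{diagonal}. The cusp $\infty_{a,b}$ lies on the component labelled $ab$, and $\sigma\infty_{a,b}=\infty_{a,\kappa_\Sigma(\sigma)b}$. Put $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

Up to sign, the residue of the Chern class of a symbol is the Kummer class of its tame symbol. We first check that roots of unity in tame symbols can be ignored. The group $G$ acts on the cusps through an abelian quotient, so $c$ is an automorphism of the Galois module of cuspidal divisors. By Proposition~\ref{prop:alg}(b), with $F_0$ enlarged if necessary, $c$ acts as $-1$ on the Iwasawa cohomology of this module modulo torsion. The twist used to define $\cZ$ anticommutes with $c$. Before the twist, $c$ acts on tame symbols by complex conjugation. So modulo torsion we may replace each tame symbol by its absolute value.

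By \cite[\S1.9]{Kato}, the Siegel unit attached to the point $q^{a/L}\zeta_L^b$ has order
\[
B_L(a)=\tfrac L2\bigl(d^2B_2(\{a/L\})-B_2(\{da/L\})\bigr)
\]
in $q^{1/L}$. Its leading coefficient is a root of unity if $a\neq0$, and a root of unity times
\[
u_L(b)=(1-\zeta_L^b)^{d^2}/(1-\zeta_L^{db})
\]
if $a=0$. Up to roots of unity, the tame symbol of $z_L$ is therefore $u_L(b)^{\pm B_L(a)}$ at $\infty_{a,b}$, and it is trivial away from the diagonal cusps and their translates by $S$. The same holds at every higher level. Siegel units are even, so $Sz_L=-z_L$. Hence, modulo torsion,
\[
\partial\cZ_L=(1-S)\cZ_\infty,
\]
where $\cZ_\infty$ is the component of $\partial\cZ_L$ along the diagonal cusps.

We also have $\partial\delta_L=\pm(1-S)\infty_{1,1}$. The stabilizer of $\infty_{1,1}$ in $\GL_2(\Z/L)$ is generated by $-1$ and the unipotent subgroup, and it fixes every diagonal cusp. So $x(1-S)\infty_{1,1}=0$ implies $x(1-S)\cZ_\infty=0$. This proves (a).

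For (b), let $m(y)$ be the sum over the diagonal cusps of $\psi(a)\chi(b)$ times the residue of $y$ at $\infty_{a,b}$. Then $G$ acts on $m(y)$ by $\chi$, and $Z$ acts by $\chi\psi=\kappa^{-1}\det T_0$. Clearly $m(\bdelta)=\pm\lambda_d$. Each diagonal cusp corresponds to two pairs $(a,b)$. So $2m(\cZ)$ is, up to sign, the product of two factors. The first is the image of $(u_{L'})_{L'}$ under $b\mapsto\chi(b)b_p^{-1}[b]^{-1}$, which is $(d^2-d[d])\bc$. The second is the integral of $\psi(a)a_p^{-1}[a]^{-1}$ against the Bernoulli measure $(B_{L'})_{L'}$ on $Z$. By the Kummer congruences, this integral is $-(d^2-d[d])\Theta$.
\end{proof}

\section{The main conjecture in families}\label{sec:fam}

\subsection{Proof of Theorem~\ref{thm:C}}
Choose $F_0$ in \S\ref{ss:loc} so that the given family is an $\cR$-module, and fix $b$, $\beta$ and $\bu$ as in Proposition~\ref{prop:alg}. We lift $\bu$ to $\Z_p[[G]]_\Omega$. In the first four steps, $(O,T)$ denotes any modular representation that is an $\cR$-module. Define $h(T)\in O_\Omega[1/p]$ and $\eta(T)$ by
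\[
\bz_V=h(T)\cdot\beta\circ(1-c),\qquad\eta(T)=h(T)\det(\bu\mid T).
\]
The element $h(T)$ depends only on $V$. By Proposition~\ref{prop:alg}(c), we have $\bz_V=\eta(T)\,b(T)$, and in particular $\eta(T)\in\Frac O[[X]]$. From now on, $\cZ$ and $\bdelta$ stand for their projections to $\wH^\circ$.

\medskip
\noindent\emph{Step 1. There is $\ba\in\Z_p[[\cG]]_\Omega$ such that $\ba(1-c)=h(V_f)(1-c)$ on every $V_f$ occurring in $\Hsc$.}

Let $\Upsilon$ be the operator acting as $h(V_f)(1-c)$ on each $V_f\otimes\pi_f$. Let $y\in\Hsc\cap H_L$. Write $y=x\delta_L$ with $x\in\Z_p[\GL_2(\Z/L)]$, and take $d\equiv1\pmod L$. The element $\beta^{-1}(x\cZ_L)$ lies in $(H_L^\circ)_\Omega$. Its Eisenstein projection vanishes by Proposition~\ref{prop:res}(a), and its cuspidal projection is $\lambda_d\Upsilon y$ by Theorem~\ref{thm:rec}(a). Since $\lambda_d$ is a unit, $\Upsilon$ preserves $(\Hsc\cap H_L)_\Omega$.

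Write $\Upsilon=\sum_n\Upsilon_nX^n$. By Theorem~\ref{thm:comm}, each $\Upsilon_n$ lies in the image of $\Z_p[[\cG]]$ in $\prod_L\End(\Hsc\cap H_L)$, and $\Upsilon_n\to0$ there as $n\to-\infty$. Null sequences lift along surjections of metrizable compact groups. So $\Upsilon$ is induced by some $\ba'\in\Z_p[[\cG]]_\Omega$.

If $p$ is odd, take $\ba=\ba'/2$. If $p=2$, let $\ba''$ be the twist of $\ba'$ by the character $\omega$ of $G$. It acts on $V_f$ as $\ba'$ acts on $V_f\otimes\omega$, that is, as $h(V_f\otimes\omega)(1+c)$. The element $\ba=(\ba'+\ba'')/2$ is integral, because it is the restriction of the measure $\ba'$ to $\ker\omega$. It has the required property.

\medskip
\noindent\emph{Step 2. We have $\ba(1-c)=h(T)(1-c)$ on every modular $T$.}

For every $d$, we have
\begin{equation}\label{eq:key}
\beta^{-1}(\cZ)=\ba(1-c)\bdelta\qquad\text{in }\wH^\circ_\Omega.
\end{equation}
Indeed, the two sides have the same supercuspidal projections, by Step~1 and Theorem~\ref{thm:rec}(a). So Lemma~\ref{lem:dense} applies to each coefficient of their difference. Now apply the map $m$ of Theorem~\ref{thm:rec}(b) to \eqref{eq:key}. Since $\beta$ is natural and $V_-$ is a line, the claim follows.

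Thus $h(T)$ is the eigenvalue of $\ba$ on $T^-$. In particular,
\begin{equation}\label{eq:trace}
h(T)\in O_\Omega,\qquad2h(T)=\tr(\ba(1-c)\mid T).
\end{equation}

\medskip
\noindent\emph{Step 3. We have $\eta(T)\in O[[X]]$.}

By \eqref{eq:trace}, the element
\[
\boldsymbol\eta=\bigl(\ba(1-c)+(\ba(1-c))^*\bigr)\,\bu\bu^*\in\Z_p[[\cG]]_\Omega
\]
acts on $T$ as the scalar $2\eta(T)$. Suppose first that $V$ occurs in $\Hsc$. Then $\eta(T)$ has no pole at the height one primes not containing $p$, by Theorem~\ref{thm:Kato}. It has none at the prime containing $p$, by \eqref{eq:trace}. So $\eta(T)\in O[[X]]$.

The coefficients in $\boldsymbol\eta$ of the negative powers of $X$ therefore kill $\Hsc$. By Lemma~\ref{lem:dense} they kill $\wH^\circ$. For general $T$ they then kill the nonzero image of the map $m$ in Theorem~\ref{thm:rec}(b). Since they act on $T$ by scalars, they kill $T$.

\medskip
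\noindent\emph{Step 4. The power series $\eta(T)$ is a unit.}

Let $\varpi$ be a uniformizer of $O$, and let $\bar\chi_1,\bar\chi_2$ be the constituents of $T/\varpi T$, viewed as characters of $\cG$. Being an eigenvalue of $\ba$, the element $h(T)$ is congruent to one of the $\bar\chi_i(\ba)$, say to $\bar\chi_1(\ba)$. If $p$ is odd, \eqref{eq:trace} shows that we may take $\bar\chi_1$ to be the odd constituent.

Choose $\chi$ and $\psi$ as in \S5.2 with $\chi\equiv\bar\chi_1$ and $\kappa\psi\equiv\bar\chi_2$ on $G$, and form $T_0$. Let $h_0\in O_\Omega$ be the scalar by which $\ba$ acts on $O(\chi)\subset T_0$, and put $\eta_0=h_0\det(\bu\mid T_0)$. Then
\[
\eta(T)\equiv\eta_0\pmod{\varpi}.
\]
Applying the map of Proposition~\ref{prop:res}(b) to \eqref{eq:key} gives
\[
2h_0\,\beta(1)=\pm\tfrac12\Theta\bc.
\]
Applying the linear map of Theorem~\ref{thm:classical}(ii) to this equation, we see that $h_0$ is a unit of $O_\Omega$. Hence so is $\eta_0$. By Proposition~\ref{prop:alg}(c), the same equation says that $\eta_0b(T_0)$ is the map $1\mapsto\pm\frac12\Theta\bc$. So $\eta_0\in\Frac O[[X]]$, and by Theorem~\ref{thm:classical}(i) it is a unit at all other height one primes. Therefore $\eta_0\in O[[X]]^\times$, and the congruence gives $\eta(T)\in O[[X]]^\times$.

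\medskip
\noindent\emph{Step 5. Interpolation.}

Now let $(R,T)$ be the given modular family, and note that $R$ is torsion-free. Put
\[
\mathbf t=\tr(\ba(1-c)\mid T)\in R_\Omega,\qquad\eta=\tfrac12\,\mathbf t\cdot\det(\bu\mid T).
\]
At each modular point $x$, with specialization $T_x$, the element $\eta$ specializes to $\eta(T_x)$. By Step~3 and the definition of a modular family, $\eta\in\frac12R[[X]]$. We claim that $\eta\in R[[X]]$. This is clear for odd $p$, so let $p=2$.

In case (a), $R$ embeds in $O$ at a modular point and $\frac12R\cap O=R$, so the claim follows from Step~3. In case (b), every element of $\Z_2[[\cG]]$ has trace in $2R$, so $\mathbf t\in2R_\Omega$. In case (c), Step~2 gives the identity $\mathbf t(1-c)=2\ba(1-c)$ on $T$. Each coefficient of $\mathbf t$ therefore kills the entries of $1-c$ modulo $2$, and again $\mathbf t\in2R_\Omega$.

The ring $R[[X]]$ is local, and $\eta$ specializes to a unit by Step~4. So $\eta\,b(T)$ is a basis of $\Delta(T)$, and it specializes to Kato's element at every modular point. It is unique because the modular points separate the elements of $R$.\qed

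\subsection{Proof of Theorem~\ref{thm:B}}
Let $R$ be a local factor of $\Z_p[\Gal(F/\Q)]$, on which $G$ acts by the inverse of the tautological character. The specializations of $T=T_pE\otimes R$ at characters come from twists of the newform of $E$. So $T$ is a residually reducible modular family. If $p=2$, then $G$ acts unipotently on $E[2]$. All traces on $T_2E$ are then even, and condition (b) of Theorem~\ref{thm:C} holds.\qed

\section{The equivariant form of Mazur's conjecture}\label{sec:Mazur}

Let $E$, $p$, $F$ and $\Sigma$ be as in Theorem~\ref{thm:A}. Since $E[p]$ is reducible, the reduction at $p$ is ordinary. Choose an integer $m$, with set of prime factors $\Sigma\smallsetminus\{p\}$, such that $F\subset\Q(\mu_{mp^\infty})$. Put
\[
\wL=\Z_p[[\Gal(\Q(\mu_{mp^\infty})/\Q)]],\qquad\bT=T_pE\otimes\wL,\qquad\bT^{\rm quo}=T_p\tilde E\otimes\wL.
\]

\subsection{The Coleman map}
Apply Theorem~\ref{thm:B} to $\Q(\mu_{mp})$, or to $\Q(\mu_{4m})$ if $p=2$. It gives a basis of $\det^{-1}_{\wL}C(\bT)$, corresponding to a map $\bz:\bT_-\to\rH^1(G,\bT)[1/p]$. Let $v\in\rH^1(E(\C),\Z)\subset T_pE$, and write the dual exponential of $\bz(v)$ over $\Q(\mu_{mp^n})$ as $y_n\omega_E$. For the Weil restriction of $E$, formula \eqref{eq:ERL} reads
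\begin{equation}\label{eq:ERL-E}
\sum_\sigma\chi(\sigma)\sigma(y_n)=\langle v,\gamma^\pm\rangle\,\frac{L_\Sigma(E,\chi,1)}{\Omega_E^\pm},\qquad\pm=\chi(-1).
\end{equation}

We recall the Coleman map of an unramified representation (see \cite[Prop.~17.11]{Kato} and \cite[Thms.~II.1.3 and IV.2.1]{CC}). Since $\alpha_p$ is not a root of unity, $\rH^2(\Q_p,\bT^{\rm quo})$ is finite, and there is an injective $\wL$-linear map with finite cokernel
\[
{\rm Col}:\rH^1(\Q_p,\bT^{\rm quo})\to(\Z_p\otimes\Z[\mu_m])[[\Z_p^\times]].
\]
Let $x$ have dual exponentials $y_n\omega_E$, and let $\chi=\chi_m\chi_p$ with $\chi_p$ of conductor $p^n>1$. Then
\begin{equation}\label{eq:Col}
\sum_\sigma\chi(\sigma)\sigma(y_n)=\Bigl(\frac{\alpha_p\chi_m(p)}{p}\Bigr)^n\tau(\chi_p)\sum_{\sigma\in(\Z/m)^\times}\chi_m(\sigma)\,(\sigma\,{\rm Col}(x))(\bar\chi_p).
\end{equation}

\begin{lemma}\label{lem:Col}
The target of ${\rm Col}$ is free of rank one over $\wL$. For a suitable basis,
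\[
{\rm Col}(\bz(v))=\bigl(\langle v,\gamma^+\rangle\tfrac{1+c}2+\langle v,\gamma^-\rangle\tfrac{1-c}2\bigr)\cL^\Sigma,
\]
where $\cL^\Sigma$ satisfies \eqref{eq:Lp}. The images of these elements in $\Lambda_F[1/p]$ generate $\fI^\Sigma(E/F_\infty)$.
\end{lemma}

\begin{proof}
Let $m_0$ be the product of the primes dividing $m$, and put $\xi=\sum_{m_0\mid m'\mid m}\zeta_{m'}$. Let $m_\chi$ be the least common multiple of $m_0$ and the conductor of $\chi_m$. Only $m'=m_\chi$ contributes to the resolvent
\[
\sum_{\sigma\in(\Z/m)^\times}\chi_m(\sigma)\sigma(\xi)=\frac m{m_\chi}\sum_{a\in(\Z/m_\chi)^\times}\chi_m(a)\zeta_{m_\chi}^a,
\]
and this is a $p$-adic unit. So $\xi$ is a basis of the target. By \eqref{eq:ERL-E}, \eqref{eq:Col} and the product formula for Gauss sums, the coordinate of ${\rm Col}(\bz(v))$ takes at $\bar\chi$ the value
\[
\frac{m_\chi}m\chi_p(m_\chi)\cdot\langle v,\gamma^\pm\rangle\cdot\frac{p^n}{\alpha_p^n\tau_\Sigma(\chi)}\cdot\frac{L_\Sigma(E,\chi,1)}{\Omega_E^\pm}.
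\]
The integer $m_\chi$ depends only on the restriction of $\chi$ to the kernel of $(\Z/m)^\times\to(\Z/m_0)^\times$, which has order prime to $p$. So the first factor is interpolated by a unit of $\wL$, which we absorb into the basis.

Finally, the pair $(\langle v,\gamma^+\rangle,\langle v,\gamma^-\rangle)$ runs over $\Z^2$ if $\Delta_E>0$, and over the pairs of integers of equal parity if $\Delta_E<0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Let $\cS$ be the fibre of the localization map $C(\bT)\to R\Gamma(\Q_p,\bT^{\rm quo})$. It is a perfect complex over $\wL$. Let $\widetilde\X$ be the Pontryagin dual of $\rH^1(\cS\otimes^{\mathbb L}_{\wL}\Lambda_F^\vee)$. By Shapiro's lemma there is an exact sequence
\begin{equation}\label{eq:Sel}
E(F_\infty)[p^\infty]\to\bigoplus_{w\mid p}\tilde E(k_w)[p^\infty]\to\widetilde\X^\vee\to{\rm Sel}^\Sigma(E/F_\infty)\to0,
\end{equation}
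where the $k_w$ are the residue fields of $F_\infty$ above $p$. These are finite, so $\X^\Sigma(E/F_\infty)$ has finite index in $\widetilde\X$.

\medskip
\noindent\emph{Step 1. Height one primes.} Let $\fp$ be a height one prime of $\Lambda_F$, and use the same letter for its preimage in $\wL$. Over the residue field at $\fp$, the complex $\cS$ has no cohomology in degree $3$, because $\rH^2(\Q_p,\bT^{\rm quo})$ is finite. It has none in degree $0$ either. If $p\notin\fp$, this holds because $V_pE$ is absolutely irreducible. If $p\in\fp$, it holds because the tautological character has infinite order modulo $\fp$. By Theorem~\ref{thm:Kato} and Rohrlich's theorem, the only cohomology of $\cS\otimes\Frac\Lambda$ is $\bT_-\otimes\Frac\Lambda$, which sits in degree $2$ and has rank one. Therefore
\[
\cS_\fp\simeq\bigl[\wL_\fp^{\,a}\xrightarrow{\ D\ }\wL_\fp^{\,a+1}\bigr]
\]
in degrees $1$ and $2$, with $D$ injective. The module $\widetilde\X_\fp$ is the cokernel of the transpose of $D$ over $\Lambda_{F,\fp}$. So its Fitting ideal is generated by the maximal minors of $D$.

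Under the identification $\det^{-1}\cS\otimes\Frac\Lambda=\Hom_{\wL}(\bT_-,\Frac\wL)$, a basis of $\det^{-1}\cS_\fp$ corresponds to the functional on $\rH^2(\cS)_\fp$ given by these minors. By Theorem~\ref{thm:B}, and because ${\rm Col}$ is an isomorphism at $\fp$, the functional ${\rm Col}\circ\bz$ also corresponds to a basis. The group $\bT(-1)_G$ vanishes at $\fp$, for the same reasons as in degree $0$. So \eqref{eq:PT} shows that $\rH^2(\cS)_\fp\to(\bT_-)_\fp$ is onto. Hence the minors of $D$ generate the ideal ${\rm Col}(\bz(\bT_-))_\fp$.

By Lemma~\ref{lem:Col}, this proves the equality at $\fp$. The ring $\Lambda_F$ is Cohen--Macaulay, so it is the intersection of its localizations at height one primes. It follows that $\fI^\Sigma(E/F_\infty)\subset\Lambda_F$.

\medskip
\noindent\emph{Step 2. The case $E(F)[p]=0$.} Here $p$ is odd, and $E(F_\infty)[p]=0$. We may replace $C(\bT)$ by the perfect complex $R\Gamma(G,\bT)$ in the definition of $\cS$, without changing $\widetilde\X$. The new complex has Euler characteristic zero. Over each residue field of $\Lambda_F$, it has no cohomology in degree $0$, and none in degree $3$ by Poitou--Tate duality. So $\widetilde\X$ has projective dimension at most one over $\Lambda_F$.

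Let $I\subset\Gal(F_\infty/\Q)$ be the inertia group at $p$. By \eqref{eq:Sel}, $\widetilde\X/\X^\Sigma(E/F_\infty)$ is the quotient of $\Z_p[\Gal(F_\infty/\Q)/I]$ by the non-zero-divisor ${\rm Frob}_p-\alpha_p$. This has finite projective dimension over $\Lambda_F$, since $I$ has no element of order $p$. Hence $\X^\Sigma(E/F_\infty)$ has finite projective dimension. As a submodule of $\widetilde\X$, it has no nonzero finite submodule. By the Auslander--Buchsbaum formula its projective dimension is at most one, so its Fitting ideal is generated by a non-zero-divisor. This ideal agrees with $(\cL^\Sigma)$ at all height one primes, and so the two are equal.\qed

\end{document}
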